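\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\interior}{int}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{obs}{Remark}[section]

\title[Expansive homeomorphisms and local product structure]{Expansive Homeomorphisms with and without Local Product Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an expansive homeomorphism without wandering points of a closed connected $n$-manifold. We prove that the set of points where $f$ has no local product structure either has dimension at most $n-2$ or is the whole manifold, and that the second case occurs. For every $n\geq 23$ we construct volume preserving ergodic expansive homeomorphisms with no local product structure at any point. In some of them the periodic points are nowhere dense. In others they are dense, and these give a continuum of conjugacy classes on one manifold. We also answer in the negative two questions on the persistence and the entropy of expansive homeomorphisms.
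\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $M$ is a closed connected manifold of dimension $n$. A homeomorphism $f$ of $M$ is expansive if there is a fixed positive distance which every pair of different orbits exceeds at some time.

The classical examples are Anosov diffeomorphisms, pseudo-Anosov maps and their products. Lewowicz \cite{L2} and Hiraide \cite{H} showed that on surfaces there are no others, up to conjugacy. The heart of their work is that expansivity alone forces a local product structure away from finitely many points. In higher dimensions some recurrence must be assumed, because the quasi-Anosov diffeomorphism of Franks and Robinson \cite{FR} has no local product structure on its open and dense wandering set. The natural assumption is $\Omega(f)=M$. Under it, Vieitez \cite{V3} proved that an expansive $C^{1+\theta}$ diffeomorphism of a $3$-manifold is conjugate to a linear Anosov map.

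For homeomorphisms, the theory was developed under the stronger hypothesis that topologically hyperbolic periodic points are dense. This was done by Vieitez \cite{V1,V2} in dimension $3$, and by Artigue, Brum and Potrie \cite{ABP} in every dimension. They obtain a local product structure on an open dense set, and a classification in codimension one. Two matters were left open. The first is whether the hypothesis on periodic points is really needed, or follows from $\Omega(f)=M$. The second is the nature of the singular set. In particular, the index of the hyperbolic periodic points was shown to be constant only in codimension one and for $n\leq 4$.

In this work we prove a dichotomy. If $\Omega(f)=M$ and a single point has a local product structure, then the singular set has codimension at least two, the index is constant and $f$ is mixing. Our main result is that the remaining case, in which every point is singular, occurs, even for ergodic volume preserving homeomorphisms. So neither transitivity nor density of periodic points can replace the hypothesis of \cite{ABP}, and the first of these properties does not imply the second.

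The examples come from a closing lemma which keeps the expansivity constant. Suppose that stable and unstable sets have dimension well below $n/2$. Then, for a generic arc, no orbit has the past of one point of the arc and the future of another. If we push along the arc inside a thin tube, the itineraries we create are new, and cannot be confused with old ones. We apply this infinitely many times, starting from a chain transitive map built from the example of \cite{FR}.

The closest earlier construction is due to Artigue \cite{A}, who used the spare dimension in the wandering set of that example to produce a local stable set which is not locally connected. His perturbation creates no recurrence. Our passage to the limit is in the spirit of Anosov and Katok \cite{AK}.

\subsection{Definitions and statement of the results}

\begin{defi}
A homeomorphism $f\colon M\to M$ is \emph{expansive with constant} $\alpha>0$ if $\sup_{i\in\Z}\dist(f^i x,f^i y)>\alpha$ whenever $x\neq y$.
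\end{defi}

We write $W^s(x)$ for the set of $y$ with $\dist(f^ix,f^iy)\to 0$ as $i\to+\infty$, and $W^s_\eps(x)$ for the set of $y$ with $\dist(f^ix,f^iy)\leq\eps$ for all $i\geq 0$. The sets $W^u(x)$ and $W^u_\eps(x)$ are defined using $f^{-1}$.

\begin{defi}
A \emph{box} is an open embedding $h\colon\R^s\times\R^u\to M$, with image $O$, such that for some $\eps\in(0,\alpha]$ and every $z=h(a,b)$
\[
h(\R^s\times\{b\})=W^s_\eps(z)\cap O,\qquad h(\{a\}\times\R^u)=W^u_\eps(z)\cap O.
\]
The points of $O$ have a \emph{local product structure} and are called \emph{regular}. A point which lies in no box is \emph{singular}.
\end{defi}

\begin{obs}\label{uniform}
By compactness, the diameter of $f^i(W^s_\alpha(x))$ tends to $0$ uniformly in $x$ as $i\to+\infty$. Hence, for each $\eps\leq\alpha$, the sets $W^s_\alpha(x)$ and $W^s_\eps(x)$ coincide in a ball about $x$ whose radius depends only on $\eps$. The same holds for unstable sets. So we may take $\eps=\alpha$ after shrinking a box, and the set $\reg$ of regular points is open and invariant.
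\end{obs}

An \emph{$\eps$-rectangle} is a compact set $E$ such that $W^s_\eps(y)\cap W^u_\eps(z)$ is a point of $E$ for all $y,z\in E$. The following is proved in Section \ref{secsing}.

\begin{teo}\label{teo1}
Let $f\colon M\to M$ be expansive with $\Omega(f)=M$, and suppose that some point is regular. Then the singular set has topological dimension at most $n-2$, and all boxes have the same dimensions $s$ and $u$. Moreover, periodic points are dense, $f$ is topologically mixing, and $M$ is a finite union of $\eps$-rectangles for every small $\eps>0$.
\end{teo}

Fried \cite{Fr} proved that an expansive system with a finite cover by rectangles has Markov partitions and a rational zeta function, so this also holds for $f$.

A periodic point of period $m$ is \emph{topologically hyperbolic of index} $r$ if $f^m$ is locally conjugate there to the map $(a,b)\mapsto(a/2,2b)$ of $\R^r\times\R^{n-r}$.

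\begin{cor}
If $f$ is expansive and its topologically hyperbolic periodic points are dense, then all of them have the same index and $f$ is topologically mixing.
\end{cor}

\begin{proof}
These points are regular by \cite[Theorem 1.1]{ABP}, and their index is the dimension $s$ of a box. Since $\Omega(f)=M$, Theorem \ref{teo1} applies.
\end{proof}

Let $X=\T^3\#\T^3$. Our main result is proved in Sections \ref{sectubes} to \ref{seclimit}.

\begin{teo}\label{teo2}
Let $n=21$ or $n\geq 23$, and let $M=X^7\times\T^{n-21}$. There are expansive homeomorphisms $f$ of $M$ which preserve volume, are ergodic, and have no regular point. They can be chosen to have either one of the following properties.
\begin{enumerate}
\item[(a)] All periodic points of $f$ lie in a compact set $Z$ of dimension at most $n-2$. Also, $f$ is a uniform limit of homeomorphisms all of whose orbits tend to $Z$ in the future and in the past.
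\item[(b)] The periodic points of $f$ are dense.
\end{enumerate}
Those of type \textup{(b)} realize a continuum of different sequences $(\#\mathrm{Fix}(f^m))_{m\geq1}$.
\end{teo}

Thus one manifold carries a continuum of pairwise non-conjugate transitive expansive homeomorphisms, and their zeta functions need not be rational. We do not claim that the dimension $21$ is optimal, nor that the examples can be made smooth.

Following Lewowicz \cite{L1}, the positive semiorbit of $x$ is \emph{persistent} if, for each $\eps>0$, every homeomorphism $F$ close enough to $f$ has a point $y$ with $\dist(f^ix,F^iy)\leq\eps$ for all $i\geq0$. Negative semiorbits are treated in the same way. Lewowicz and Cerminara asked whether all semiorbits of an expansive homeomorphism are persistent (\cite[Problem 10.2]{LC}, see \cite[Section 3]{P}).

\begin{cor}
There is a volume preserving expansive homeomorphism of a closed manifold such that, for almost every point, neither semiorbit is persistent.
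\end{cor}

\begin{proof}
Take $f$ of type (a). By ergodicity, both semiorbits of almost every point are dense. If $\eps<\max_x\dist(x,Z)$, a semiorbit which tends to $Z$ cannot stay within $\eps$ of a dense one.
\end{proof}

It is also asked in \cite[Section 3]{P} whether an expansive homeomorphism minimizes entropy in its isotopy class. In the Appendix a simple variant of our perturbation shows that it need not.

\begin{prop}\label{entropy}
One isotopy class of the $9$-manifold $X^3$ contains expansive homeomorphisms of arbitrarily large topological entropy.
\end{prop}

We use these facts from \cite[Chapters III and IV]{HW}. Dimension is subadditive under products, and a countable union of compact sets of dimension at most $d$ has dimension at most $d$. A set with empty interior in an $m$-manifold has dimension less than $m$. A closed subset of $M$ of dimension at most $n-2$ is nowhere dense and separates no connected open set.

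\section{Dimension of the singular set}\label{secsing}

In this section $f$ satisfies the hypotheses of Theorem \ref{teo1}. We denote by $B^s$ and $B^u$ the closed unit balls of $\R^s$ and $\R^u$.

\begin{lema}\label{perdense}
Periodic points are dense in $\reg$.
\end{lema}

\begin{proof}
Let $h$ be a box with small image and let $x=h(0,0)$. As $x$ is nonwandering, there are $z=h(a,b)$ and an arbitrarily large $m$ with $z$ and $f^mz$ arbitrarily close to $x$. By Remark \ref{uniform}, all of $f^mh(B^s\times\{b\})$ is close to $x$. Apply Brouwer's theorem to the first coordinate of $h^{-1}f^mh(\cdot,b)$. It gives a point $y=h(a',b)$ such that $f^my$ lies in the disc $\Delta=h(\{a'\}\times B^u)$. Now $f^{-m}\Delta$ is a very small subset of $W^u_\alpha(y)$ containing $y$, so $f^{-m}\Delta\subset\Delta$. Hence $\Delta$ contains a fixed point of $f^m$.
\end{proof}

Let $q=h(0,0)$ be a regular periodic point. For a large multiple $m$ of its period, the embedded discs
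\[
D^s_q=f^{-m}h(B^s\times\{0\}),\qquad D^u_q=f^{m}h(\{0\}\times B^u)
\]
contain $W^s_\alpha(q)$ and $W^u_\alpha(q)$ in their respective interiors.

In \cite{V1} and \cite[Proposition 3.1]{ABP}, homology is used to make such discs intersect near a given periodic point. We need this near an arbitrary point. It will follow from the fact that only finitely many homology classes are available.

\begin{lema}\label{types}
Let $0<\eps\leq\alpha/2$. Then $\overline\reg$ is a finite union of compact sets $E$, each containing a regular periodic point, such that $W^s_\eps(y)\cap W^u_\eps(z)\neq\emptyset$ for all $y,z\in E$.
\end{lema}

\begin{proof}
Fix $x\in M$ and two closed cubes $B'\subset\interior B$ centred at $x$ in a chart. Take $B$ so small that $W^s_\eps(y)\cap B\subset W^s_{\eps/2}(y)$ for all $y\in B$, and likewise for unstable sets. The compact sets $W^s_\eps(x)\cap B$ and $W^u_\eps(x)\cap B$ meet only at $x$. So they have compact polyhedral neighborhoods $P^s$ and $P^u$ in $B$ with $P^s\cap P^u\subset\interior B'$. Put $Q^s=P^s\setminus\interior B'$ and $Q^u=P^u\setminus\interior B'$.

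We use homology with coefficients in $\Z/2$. For $s+u=n$, the map $(y,z)\mapsto y-z$ induces a pairing of finite groups
\[
H_s(P^s,Q^s)\times H_u(P^u,Q^u)\to H_n(\R^n,\R^n\setminus\{0\})=\Z/2 .
\]

Let $q$ be a regular periodic point close to $x$. Put $S_q=W^s_\eps(q)\cap\interior B$ and $U_q=W^u_\eps(q)\cap\interior B$. Local stable and unstable sets vary upper semicontinuously, so $S_q\subset P^s$ and $U_q\subset P^u$. The positive iterates of $f$ are equicontinuous on $D^s_q$, and $S_q\subset W^s_{\eps/2}(q)$. Therefore $S_q$ is open in the interior of $D^s_q$, and it is an $s$-manifold. Its fundamental class along the compact set $S_q\cap B'$ gives a class $[S_q]\in H_s(P^s,Q^s)$. We define $[U_q]$ in the same way.

If $S_q\cap U_{q'}=\emptyset$, then $[S_q]$ and $[U_{q'}]$ pair to $0$. On the other hand $S_q\cap U_q=\{q\}$. So the pairing of $[S_q]$ with $[U_q]$ is the local degree at the origin of $(a,b)\mapsto h(a,0)-h(0,b)$, where $h$ is a box centred at $q$. The homotopy
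\[
h(a,-tb)-h(0,(1-t)b),\qquad 0\leq t\leq1,
\]
vanishes only at the origin and ends at a local homeomorphism. So this degree is $1$.

The triple $(s,[S_q],[U_q])$ takes finitely many values, and we have shown that $S_q\cap U_{q'}\neq\emptyset$ when $q$ and $q'$ give the same triple. By compactness of $M$, the regular periodic points are covered by finitely many classes with the required intersection property. This property passes to closures, and the closures cover $\overline\reg$ by Lemma \ref{perdense}.
\end{proof}

The dimension estimate below is modelled on the classical one for invariant subsets of Anosov systems, see \cite{Hi}.

\begin{proof}[Proof of Theorem \ref{teo1}]
Let $E$ be one of the sets of Lemma \ref{types}, with $\eps\leq\alpha/4$, and let $q\in E$ be a regular periodic point. For $y,z\in E$ the set $W^s_\eps(y)\cap W^u_\eps(z)$ is a single point $[y,z]$, which depends continuously on $(y,z)$. By expansivity, $y\mapsto([q,y],[y,q])$ embeds $E$ in $D^s_q\times D^u_q$.

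The set $\Sigma=\overline\reg\setminus\reg$ is compact and invariant. Let $Y^s\subset D^s_q$ and $Y^u\subset D^u_q$ be the two projections of $\Sigma\cap E$. The positive orbit of every point of $Y^u$ tends to $\Sigma$. By Lemma \ref{perdense}, the points whose positive orbit tends to a regular periodic orbit are dense in $h(\{0\}\times B^u)$, hence in $D^u_q$. So $Y^u$ has empty interior in $D^u_q$, and $\dim Y^u\leq u-1$. Similarly $\dim Y^s\leq s-1$. It follows that $\dim(\Sigma\cap E)\leq n-2$, and so $\dim\Sigma\leq n-2$.

Thus $M\setminus\Sigma$ is connected. As $\reg$ is a nonempty open and closed subset of it, $\reg=M\setminus\Sigma$. The dimensions of the boxes are locally constant on $\reg$, hence constant. Periodic points are dense by Lemma \ref{perdense}. The sets $\{[y,z]:y,z\in E\}$ are $2\eps$-rectangles and they cover $M$.

It remains to prove mixing. Let $q$ be any regular periodic point, and let $O$ be the image of a box which meets $\overline{W^u(q)}$. For every periodic $p\in O$, the set $W^s(p)$ meets $W^u(q)$. Iterating by a common period gives $p\in\overline{W^u(q)}$, so $O\subset\overline{W^u(q)}$. Since $\reg$ is connected and dense, $W^u(q)$ is dense in $M$. Now let $V$ and $V'$ be nonempty open sets, and take such a point $q\in V$, of period $m$. For $0\leq i<m$ choose $y_i\in V'\cap W^u(f^iq)$. Then $f^{-jm-i}y_i\in V$ for all large $j$. So every large iterate of $V$ meets $V'$.
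\end{proof}

\section{Perturbations along tubes}\label{sectubes}

In this section $M$ is smooth and oriented. We fix $\alpha>0$ and an integer $k\geq1$ with
\begin{equation}\label{room}
2k+2<n .
\end{equation}

\subsection{Admissible pairs}

Let $F$ be a homeomorphism of $M$. A \emph{$\beta$-chain} is a finite sequence with $\dist(Fx_{i-1},x_i)<\beta$. We call $F$ \emph{chain transitive} if any point can be joined to any other by a $\beta$-chain, for every $\beta>0$.

The \emph{stable cone} $C^s(z)\subset T_zM\setminus\{0\}$ is the set of nonzero limits, in a chart, of sequences $c_j(y_j-x_j)$ with $c_j\in\R$, $x_j,y_j\to z$ and $y_j\in W^s_\alpha(x_j)$. The \emph{unstable cone} $C^u(z)$ is defined using $W^u_\alpha$. Each of these two families is closed in $TM$ minus the zero section, and is invariant under $DF$ wherever $F$ is a local diffeomorphism.

\begin{defi}
Let $G\subset M$ be open and $F$-invariant, and let $Z=M\setminus G$. The pair $(F,G)$ is \emph{admissible} if the following conditions hold.
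\begin{enumerate}
\item[(A1)] $F$ preserves orientation and is expansive with constant $\alpha$.
\item[(A2)] $\dim Z\leq n-2$ and $F|_Z$ is chain transitive. The map $F|_G$ is a smooth diffeomorphism and acts properly, that is, each compact subset of $G$ meets only finitely many of its iterates.
\item[(A3)] There are countably many smooth maps $\chi_i$, from open subsets of $M\times\R^k$ to $G$, such that for each $x\in M$ every point of $G\cap(W^s(x)\cup W^u(x))$ has the form $\chi_i(x,a)$.
\item[(A4)] $C^s(z)\cap C^u(z)=\emptyset$ for every $z\in G$. All these cones are contained in the union of countably many smooth fields of $k$-planes $E_i$, defined on open subsets of $G$.
\end{enumerate}
\end{defi}

Let $(F,G)$ be admissible. Then $F$ has no periodic point in $G$, and every orbit tends to $Z$ in both directions. In particular $F$ is chain transitive on $M$. The quotient $Q=G/F$ is a smooth oriented manifold.

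\subsection{General position}

A \emph{tube of period} $N\geq0$ is a smooth map $\Theta\colon\R\times\R^{n-1}\to G$ with
\[
\Theta(t+1,y)=F^N\Theta(t,y)
\]
which induces a smooth open embedding of $(\R/\Z)\times\R^{n-1}$ in $Q$. Its \emph{core} is the curve $\ell(t)=\Theta(t,0)$. We denote by $\hat\ell$ the union of all the iterates of $\ell(\R)$, which is closed in $G$. The \emph{transverse coordinate} $\eta(F^i\Theta(t,y))=y$ is a smooth $F$-invariant function on a neighborhood of $\hat\ell$.

\begin{defi}
A tube is \emph{generic} if the following conditions hold.
\begin{enumerate}
\item[(G1)] $W^u(z)\cap W^s(z')=\emptyset$ whenever $z,z'\in\hat\ell$ lie on different orbits.
\item[(G2)] No two different points of $\hat\ell$ are asymptotic in the future or in the past.
\item[(G3)] If $z,z'\in\hat\ell$, $u\in C^u(z)$ and $v\in C^s(z')$, then $d\eta(u)$ and $d\eta(v)$ are linearly independent.
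\end{enumerate}
\end{defi}

\begin{lema}\label{generic}
Every continuous curve $c\colon\R\to G$ with $c(t+1)=F^Nc(t)$ can be approximated, uniformly on compact intervals, by cores of generic tubes of period $N$.
\end{lema}

\begin{proof}
Say that a subset of a manifold $Y$ has codimension at least $d$ if it is covered by countably many smooth images of manifolds of dimension at most $\dim Y-d$. This property passes to preimages under submersions. So, if $V\times\Pi\to Y$ is a submersion and $\dim V<d$, then the image of $V\times\{p\}$ misses the set for almost every $p\in\Pi$.

Approximate the loop defined by $c$ in $Q$ by a smooth embedded loop. Its normal bundle is trivial, so it gives a tube $\Theta$. Consider the loops $\ell_p(t)=\Theta(t,p(t))$ in $Q$, where
\[
p(t)=p_0+p_1\cos 2\pi t+p_2\sin2\pi t,\qquad p_i\in\R^{n-1}.
\]
One can prescribe the values of $p$ at two different points of $\R/\Z$, or its value and derivative at one point. Hence the maps
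\[
(t,t',p)\mapsto(\ell_p(t),\ell_p(t')),\qquad (t,p)\mapsto\ell_p(t),\qquad (t,b,p)\mapsto b\,\ell_p'(t),
\]
where $t\neq t'$ and $b\in\R\setminus\{0\}$, are submersions to $Q\times Q$, $Q$ and $TQ$ respectively. We make them avoid the projections of three sets.
\begin{itemize}
\item The pairs $(\chi_i(x,a),\chi_j(x,a'))$. They have codimension at least $n-2k>2$.
\item The points of $G$ asymptotic to a periodic point. There are countably many periodic points, so by (A3) this set has codimension at least $n-k>1$.
\item The vectors in the sums $E_i(z)+E_j(z)$. They have codimension at least $n-2k>2$.
\end{itemize}
Choose a small $p$ for which the three sets are avoided, and replace $\Theta(t,y)$ by $\Theta(t,y+p(t))$.

The first condition gives (G1), and hence (G2) for points on different orbits. If $z$ is asymptotic to $F^jz$ with $j\neq0$, then its limit set lies in the finite set $\mathrm{Fix}(F^j)$, so $z$ is asymptotic to a periodic point. This is excluded by the second condition, and (G2) follows.

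Let $z=\ell(t)$, $u\in C^u(z)$ and $v\in C^s(z)$. By (A4), $u$ and $v$ are independent. By the third condition, $\ell'(t)$ is not in their span. Since $\ell'(t)$ spans $\ker d\eta$, we get (G3) for $z=z'$, and by invariance whenever $z$ and $z'$ lie on one orbit.

For the other pairs we replace $\eta$ by $P(t)\eta$, where
\[
P(t)=I+P_0+P_1\cos2\pi t+P_2\sin2\pi t
\]
and the $P_i$ are small matrices. This keeps what we have proved. Consider the $(t,t',u,v)$ with $t-t'\notin\Z$, $u\in E_i(\ell(t))$ a unit vector with $d\eta(u)\neq0$, and $v\in E_j(\ell(t'))$. For each $i,j$ they form a manifold of dimension $2k+1$. The map
\[
(t,t',u,v,P)\mapsto P(t)d\eta(u)-P(t')d\eta(v)\in\R^{n-1}
\]
is a submersion, and $2k+1<n-1$ by (\ref{room}). So for almost every $P$ it never vanishes. This gives (G3).
\end{proof}

\subsection{Slides}

Fix a generic tube of period $N$. Let $J=[0,1/2]$ if $N=0$, and let $J=[-b,1+b]$ with $0<b\leq1/12$ if $N>0$. Then $(t,y)$ are coordinates on
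\[
T=\Theta(J\times\{|y|\leq\rho\}).
\]

\begin{defi}
A \emph{$\rho$-slide} is a diffeomorphism $\phi$ of $M$ which is the identity outside $T$ and has on $T$ the form
\[
\phi(t,y)=(t-\delta(t,y),y).
\]
We require $0\leq\delta<1$, except that $\delta(1,0)=1$ is allowed when $N>0$. In that case we say that the slide is \emph{closing}.
\end{defi}

Any smooth $\delta$ with these bounds, with support in the interior of $T$ and with $\partial_t\delta<1$, defines a slide. In particular closing slides exist for every $\rho$ when $N>0$.

Let $F'=F\circ\phi$. A \emph{visit} of an $F'$-orbit is a time at which it lies in $T$. The function $\eta$ is $F'$-invariant. If $N=0$, each orbit has at most one visit. If $N>0$, a visit at $(t,y)$ is followed exactly $N$ steps later by a visit at
\begin{equation}\label{return}
(t+1-\delta(t,y),\,y)
\end{equation}
if this point is in $T$, and otherwise it is the last one. So $t$ does not decrease along the visits. An orbit can have infinitely many visits in the future, or in the past, only if $\phi$ is closing. In that case the orbit lies in $\hat\ell$ and those visits converge to $\ell(1)$. The only orbit with infinitely many visits in both directions is that of $\ell(1)$, which has period $N$.

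When $N>0$ we assume that there is an integer $m<N$ with the following two properties.
\begin{enumerate}
\item[(P1)] If $t,t'\in J$, $t-t'\geq1/3$ and $x\in M$, then for some $1\leq i\leq m$ we have $\dist(F^{-i}x,F^{-i}\ell(t))>\alpha$ or $\dist(F^ix,F^i\ell(t'))>\alpha$.
\item[(P2)] For each $1\leq j\leq m$ there is $0\leq i<N-j$ such that $\dist(F^{-i}\ell(1),F^{-i-j}\ell(1))>\alpha$.
\end{enumerate}
The first says that no $F$-orbit can follow a long jump along the core. The second separates the new periodic orbit from its own shifts.

The next lemma is the key step. Note that the constant does not change.

\begin{lema}\label{expansive}
If $\rho$ is small enough, then $F'$ is expansive with constant $\alpha$ for every $\rho$-slide.
\end{lema}

\begin{proof}
Otherwise there are slides with $\rho\to0$, each with two different $F'$-orbits $(x_i)$ and $(y_i)$ such that $\dist(x_i,y_i)\leq\alpha$ for all $i$. We omit the index of this sequence and pass to subsequences freely. Let $I$ be the set of visits of either orbit. It is not empty, by (A1).

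\smallskip
\emph{Step 1: $I$ is finite.} Suppose that $(x_i)$ has infinitely many visits in one direction. At those visits $\delta$ tends to $1$. By (P1), all but finitely many of them are within $m$ steps of a visit of $(y_i)$. So both orbits have infinitely many visits in that direction, and both lie in $\hat\ell$.

If $I$ is bounded in the other direction, then in that direction the two orbits are eventually $F$-orbits of different points of $\hat\ell$. They are asymptotic, which contradicts (G2). If $I$ is unbounded in both directions, then both orbits run through the periodic orbit. After shifting time and perhaps exchanging them, $x_0=\ell(1)$ and $y_i=x_{i-j}$ with $1\leq j\leq m$. As $x_{-i}=F^{-i}\ell(1)$ for $0\leq i<N$, this contradicts (P2).

\smallskip
\emph{Step 2: the orbits enter and leave the tube together.} Shift time so that $\min I=0$, with $x_0\in T$, and let $e=\max I$. We may assume that $x_i\to\bar x_i$ and $y_i\to\bar y_i$ for each $i$. Then $\bar x_0=\ell(t)$ for some $t\in J$, and $\bar y_0\in W^u_\alpha(\bar x_0)$. Here and below stable and unstable sets refer to $F$. We claim that $\bar y_0=\bar x_0$.

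If the first visit of $(y_i)$ occurs at a bounded time, then $\bar y_0\in\hat\ell$ and the claim follows from (G2). Otherwise $(\bar y_i)$ is an $F$-orbit. The sequence $(\bar x_i)$ follows $F$, except for backward jumps along $\ell$ at the limits of the visits. If $N=0$ there is one jump, of size at most $1/2$. If $N>0$, each jump has size less than $1/3$, by (P1) applied to the orbit $(\bar y_i)$. By (\ref{return}) the coordinate $t$ then grows by more than $2/3$ from one jump to the next, so there are at most two jumps.

In both cases the jumps have total size $\tau\in[0,1)$, and $\bar x_i=F^i\ell(t-\tau)$ for large $i$. Therefore
\[
\bar y_0\in W^u(\ell(t))\cap W^s(\ell(t-\tau)).
\]
By (G1), $\tau=0$. So $(\bar x_i)$ is also an $F$-orbit, and the claim follows from (A1).

The same argument applies with time counted backwards from $e$. It shows that $\phi(x_e)$ and $\phi(y_e)$ converge to one point $\ell(t')$.

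\smallskip
\emph{Step 3: the transverse coordinate.} We have $y_0\in W^u_\alpha(x_0)$ and, far enough along the sequence, $\phi(y_e)\in W^s_\alpha(\phi(x_e))$. By Step 2 we may assume that the directions of $y_0-x_0$ and of $\phi(y_e)-\phi(x_e)$ converge to unit vectors $u\in C^u(\ell(t))$ and $v\in C^s(\ell(t'))$. Since $\eta$ is invariant under $F$ and $\phi$,
\[
\eta(y_0)-\eta(x_0)=\eta(\phi(y_e))-\eta(\phi(x_e)).
\]
By (G3), $d\eta(u)$ and $d\eta(v)$ are nonzero. So the direction of the left side tends to that of $d\eta(u)$, and the direction of the right side tends to that of $d\eta(v)$. These vectors are then parallel, which contradicts (G3).
\end{proof}

\begin{prop}\label{slide}
If $\rho$ is small enough, then $(F',G')$ is admissible for every $\rho$-slide, where $G'=G\setminus\hat\ell$ if the slide is closing and $G'=G$ otherwise.
\end{prop}

\begin{proof}
Lemma \ref{expansive} gives (A1). Let $\hat T$ be the union of the $F$-iterates of $T$. It is closed in $G$, by properness.

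We check (A2). On $Z$ we have $F'=F$. If the slide is closing, we add to $Z$ the set $\hat\ell$, which is a countable union of arcs. By (\ref{return}) it consists of the periodic orbit, of orbits which go from $Z$ to it, and of orbits which go from it to $Z$. Both kinds occur, so $F'$ is chain transitive on $Z\cup\hat\ell$.

Let $K\subset G'$ be compact. If the slide is closing, $|\eta|$ is bounded away from $0$ on $K\cap\hat T$. So in either case $\delta$ is bounded away from $1$ along the orbits which meet $K$, and these orbits have a bounded number of visits. An $F'$-orbit segment from $K$ to $K$ is thus made of a bounded number of $F$-orbit segments with ends in $K\cup T$. Its length is bounded, so the action is proper.

For $j\in\Z$ put $\Psi_j=F^{-j}\circ F'^j$. This is a finite composition of conjugates of $\phi^{\pm1}$ by powers of $F$. Hence it is a smooth diffeomorphism of $M$, it is the identity outside $\hat T$, and it preserves $\eta$.

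Let $y\in G'$ be asymptotic to $x\in M$ under $F'$, in the future or in the past. In that direction both orbits tend to $Z$, so they have finitely many visits. For large $|j|$ of the corresponding sign, $\Psi_j(y)$ and $\Psi_j(x)$ are asymptotic under $F$. Thus the maps $(x,a)\mapsto\Psi_j^{-1}\chi_i(\Psi_j(x),a)$, restricted to the preimages of $G'$, give (A3).

Finally let $z\in G'$. The visits of all points near $z$ lie in one bounded interval of time. So for large $j$ the map $D\Psi_j$ sends the stable cone of $F'$ at $z$ onto the stable cone of $F$ at $\Psi_j(z)$, and $D\Psi_{-j}$ does the same for unstable cones. The pullbacks of the $E_i$ by the $\Psi_j$ therefore contain the cones of $F'$.

If $z\notin\hat T$ the cones have not changed. Since the families of cones are closed and invariant, for small $\rho$ the independence in (G3) holds for all $z,z'\in\hat T$. As $\Psi_{\pm j}$ preserve $\hat T$ and $\eta$, no vector at a point of $\hat T\cap G'$ lies in both cones of $F'$. This proves (A4).
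\end{proof}

\subsection{Connecting and closing}

We first turn chains into orbits. The use of disjoint arcs is as in Nitecki and Shub \cite{NS}.

\begin{lema}\label{connect}
For each $\eps>0$ there is $\beta>0$ with the following property. Let $(F,G)$ be admissible and let $x_0,\dots,x_N$ be a $\beta$-chain of $F$. Then there is a diffeomorphism $\psi$, with compact support in $G$ and $\eps$-close to the identity, such that $(F\psi,G)$ is admissible and $F\psi$ has an orbit segment $z_0,\dots,z_N$ in $G$ with $\dist(z_i,x_i)<\eps$.
\end{lema}

\begin{proof}
First let $O\subset G$ be open and connected, and let $V,V'\subset O$ be open and nonempty. By Lemma \ref{generic} there is a generic tube of period $0$ with core in $O$ such that $\ell(1/3)\in V$ and $\ell(1/6)\in V'$. By Proposition \ref{slide} there is a slide $\phi$ supported in $O$ such that $\phi(V)\cap V'\neq\emptyset$ and $(F\phi,G)$ is admissible.

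Choose $\beta$ so that any two points at distance less than $\beta$ lie in a connected open set of diameter less than $\eps/2$. Moving the chain by less than $\eps/2$, we may assume that the points $x_i$ and $Fx_i$ are all different and lie in $G$. As $\dim Z\leq n-2$ and $n\geq3$, we can join $Fx_{i-1}$ to $x_i$, for $1\leq i\leq N$, by pairwise disjoint arcs in $G\setminus\{x_0\}$ of diameter less than $\eps/2$. Thicken $x_0$ and these arcs to pairwise disjoint connected open sets $O_0,\dots,O_N\subset G$ of diameter less than $\eps/2$.

Put $V_0=O_0$ and $V_i'=O_i\cap F^{-1}(O_{i+1})$, which contains $x_i$. For $i=0,\dots,N-1$, apply the first paragraph to the admissible pair $(F\phi_0\cdots\phi_{i-1},G)$ and the sets $O_i,V_i,V_i'$. Call the resulting slide $\phi_i$, and put $V_{i+1}=F(\phi_i(V_i)\cap V_i')$. Then $\psi=\phi_0\cdots\phi_{N-1}$ works, with $z_N$ any point of $V_N$.
\end{proof}

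We call a periodic point \emph{null} if its fixed point index is zero for every positive iterate which fixes it. Measures are given the weak$^*$ topology. The set $G^*$ below will allow us to remove earlier periodic orbits when we create a new one. The choice $G^*=G$ is always possible.

\begin{prop}\label{close}
Let $(F,G)$ be admissible and let $G^*\supset G$. Suppose that $F$ is a limit of homeomorphisms $F^*$ with $(F^*,G^*)$ admissible. Let $\nu$ be the invariant probability on a periodic orbit of $F$, and let $V\subset M$ be open and nonempty. Then there is an admissible pair $(F',G')$, with $G'\subset G^*$, such that:
\begin{enumerate}
\item $F'$ has exactly one periodic orbit in $G^*$. It is null, it meets $V$, and its period is as large as we wish.
\item If $\nu'$ is the invariant probability on this orbit, then $(F',\nu')$ is as close to $(F,\nu)$ as we wish.
\item $F'$ is a limit of homeomorphisms which form admissible pairs with $G^*$.
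\end{enumerate}
If $G^*=G$, we can take $F'=F$ outside a compact subset of $G$.
\end{prop}

\begin{proof}
The order of the choices matters. We first choose the arc along which the orbit will be closed, and only then the orbit.

Let $O\subset V\cap G$ be a very small open ball. Take a generic tube of period $0$ for $(F,G)$ with core in $O$, and let $\gamma\colon[0,1]\to O$ parametrize a subarc of the core. By (G1) and compactness, there is $m$ such that
\begin{equation}\label{rob1}
\max_{1\leq i\leq m}\max\{\dist(F^{-i}x,F^{-i}\gamma(t)),\ \dist(F^ix,F^i\gamma(t'))\}>\alpha
\end{equation}
whenever $x\in M$ and $t-t'\geq1/6$. By (G2) there is $m'$ such that
\begin{equation}\label{rob2}
\max_{0\leq i\leq m'}\dist(F^{-i}\gamma(1),F^{-i-j}\gamma(1))>\alpha\qquad\text{for }1\leq j\leq m .
\end{equation}
These inequalities involve finitely many iterates and compact sets of parameters. So there are a neighborhood $\mathcal U$ of $F$ and $\eps>0$ such that they remain true if $F$ is replaced by an element of $\mathcal U$, and the points of $\gamma$ by points within $3\eps$ of them.

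By chain transitivity there are arbitrarily fine chains of $F$ which start at $\gamma(0)$, run many times around the support of $\nu$, and end at $\gamma(1)$. Their length $N$ is as large as we wish, in particular $N>m+m'$, and their empirical measure is as close to $\nu$ as we wish. They are also fine chains for any $F^*$ close enough to $F$. If $G^*=G$ we take $F^*=F$. Lemma \ref{connect} gives an admissible pair $(\tilde F,G^*)$, with $\tilde F\in\mathcal U$ as close to $F$ as we wish, and an orbit segment $z_0,\dots,z_N$ of $\tilde F$ in $G^*$ which follows such a chain closely.

Join $z_0$ to $z_N=\tilde F^Nz_0$ by a path $c\colon[0,1]\to O$ which is $\eps$-close to $\gamma$, and extend it by $c(t+1)=\tilde F^Nc(t)$. By Lemma \ref{generic} there is a generic tube of period $N$ for $(\tilde F,G^*)$ whose core $\ell$ approximates $c$. We can ask that $\ell|_{[0,1]}$ lie in $O$ and be $2\eps$-close to $\gamma$, and that $\tilde F^i\ell(0)$ be very close to $z_i$ for $0\leq i\leq N$.

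Choose $b\leq 1/12$ so small that, for each $t\in J=[-b,1+b]$, the point $\ell(t)$ lies in $O$ and within $3\eps$ of $\gamma(\bar t)$, where $\bar t$ is the point of $[0,1]$ nearest to $t$. If $t-t'\geq1/3$ then $\bar t-\bar t'\geq1/6$. So (\ref{rob1}) and (\ref{rob2}) give (P1) and (P2) for $\tilde F$.

Let $\phi$ be a closing $\rho$-slide, with $\rho$ so small that $T\subset O$ and Proposition \ref{slide} applies. Put $F'=\tilde F\phi$ and $G'=G^*\setminus\hat\ell$. The only periodic orbit of $F'$ in $G^*$ consists of the points $\tilde F^i\ell(0)$, $1\leq i\leq N$. Near $\ell(1)$ all the iterates of $F'^N$ preserve the coordinate $y$. Their displacement is parallel to the $t$-axis, so their index is zero. This gives (1), and also (2) because $O$ is small. For (3), multiply $\delta$ by constants which increase to $1$. The resulting $\rho$-slides are not closing, and Proposition \ref{slide} applies to them.
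\end{proof}

\section{The initial example}\label{secseed}

Here we construct an admissible pair. We start from a version of the example of \cite{FR} in which two invariant arcs join the attractor to the repeller, and we collapse these arcs. This makes the map chain transitive.

\subsection{A homeomorphism of $\T^3\#\T^3$}

Let $L\in SL(3,\Z)$ have characteristic polynomial $t^3+t-1$. In linear coordinates $(s,w)\in\R\times\C$ we have $L(s,w)=(\lambda s,\mu w)$, with $0<\lambda<1<|\mu|$. The polynomial is irreducible, so the plane $s=0$ injects in $\T^3$.

Let $D(s,w)=(\kappa(s,w),\mu w)$ be a derived from Anosov diffeomorphism of $\T^3$, with $\partial_s\kappa>0$ and with $\kappa(s,w)=|\mu|s$ near the origin. We recall its standard properties, see \cite{W,FR}.
\begin{itemize}
\item If $U$ is the basin of the source $0$, then $A=\T^3\setminus U$ is a transitive hyperbolic attractor with empty interior. On $A$ we have $\partial_s\kappa<1$, and $\partial_s$ spans the stable direction.
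\item The linear coordinates near $0$ extend to smooth coordinates $(\sigma,w)\in\R\times\C$ on $U$, in which $D(\sigma,w)=(|\mu|\sigma,\mu w)$. The point with these coordinates is $(S(\sigma,w),w)$ modulo $\Z^3$, where $S\circ D=\kappa(S,w)$.
\item There is a continuous map $H$ with $HD=LH$ which moves each point along its $s$-line. Its nontrivial fibres are the segments $I_w$, the closures of the arcs $\R\times\{w\}\subset U$, and $H(I_w)=(0,w)$. The ends of $I_0$ are fixed points $p_\pm$. The two ends of any $I_w$ converge in the past to $p_+$ and $p_-$ respectively.
\end{itemize}

On $U\setminus\{0\}$ put $r=(\sigma^2+|w|^2)^{1/2}$ and
\[
\iota(\sigma,w)=(\sigma/r^2,\,v),\qquad\text{where}\quad v=e^{i\sigma/r}\,\overline w/r^2 .
\]
Then $\iota$ is a smooth involution which sends $r$ to $1/r$, and $\iota D=D^{-1}\iota$. Glue two copies of $\T^3\setminus\{0\}$ along $U\setminus\{0\}$ by $\iota$. The result is $\T^3\#\T^3$, with a diffeomorphism which is $D$ on the first copy and $D^{-1}$ on the second. It has an attractor $A$ in the first copy and a repeller $R$ in the second. Exchanging the copies conjugates it to its inverse.

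The closures of the two half-axes $\{w=0,\ \pm\sigma>0\}$ are disjoint smooth invariant arcs from $R$ to $A$. Collapse each of them to a point, and let $P$ be the set of the two resulting points. Since the arcs are smooth, the quotient can be identified with $X=\T^3\#\T^3$ in such a way that the projection is a diffeomorphism off the arcs. We get an orientation preserving homeomorphism $g$ of $X$ which is a diffeomorphism on $X\setminus P$. The sets $A$ and $R$ embed in $X$, and now $A\cap R=P$.

On $W=X\setminus(A\cup R)$ we use the coordinates $(w,\theta)\in(\C\setminus\{0\})\times\R$, where $\sigma=|w|\sinh\theta$. Then
\begin{equation}\label{vw}
g(w,\theta)=(\mu w,\theta),\qquad vw=\Gamma(\theta):=\frac{e^{i\tanh\theta}}{\cosh^2\theta}.
\end{equation}
The curve $\log\Gamma=-2\log\cosh\theta+i\tanh\theta$ is an injective immersion. At its two ends the derivative of the real part tends to $\mp2$, and the imaginary part tends to $\pm1$. Hence there is $C>0$ such that
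\begin{equation}\label{hairpin}
|\theta-\theta'|\leq C\,|\Gamma(\theta')/\Gamma(\theta)-1|
\end{equation}
whenever the right side is small enough.

Define $h^+\colon X\to\T^3$ as $H$ on the first copy and as $0$ on $R$. Define $h^-$ symmetrically, using the second copy. These maps are well defined and continuous, and
\[
h^+g=Lh^+,\quad h^-g=L^{-1}h^-,\quad (h^+)^{-1}(0)=R,\quad (h^-)^{-1}(0)=A .
\]
On $W$ we have $h^+=(0,w)$ and $h^-=(0,v)$.

\begin{lema}\label{gexp}
The homeomorphism $g$ is expansive.
\end{lema}

\begin{proof}
As $L$ is expansive, two points whose orbits stay close enough have the same images under $h^+$ and $h^-$. So they lie in the same one of the sets $W$, $A\setminus P$, $R\setminus P$ and $P$. On $W$ these images determine $w$ and $v$, and hence $\theta$ by (\ref{vw}). Two different points of $A$ with the same image under $h^+$ are the ends of some $I_w$. In the past they converge to the two different points of $P$, so they do not stay close. The case of $R$ is symmetric.
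\end{proof}

We fix an expansivity constant $\alpha$ of $g$ so small that $h^+$ and $h^-$ send the $\alpha$-stable and $\alpha$-unstable sets of $g$ into small local invariant manifolds of $L$ and $L^{-1}$. We also ask that, within $A$ and within $R$, these sets lie in the local invariant manifolds of the hyperbolic set.

\begin{lema}\label{gcones}
For $g$ we have $C^s(z)\subset\R\partial_s$ if $z\notin R$. Symmetrically, $C^u$ lies in a smooth line field on $X\setminus A$. Moreover $C^s(z)\cap C^u(z)=\emptyset$ for every $z\notin P$.
\end{lema}

\begin{proof}
Let $x,y$ be close to $z\notin R$, with $y\in W^s_\alpha(x)$. Their images under $h^+$ lie on a short $s$-segment, so $x$ and $y$ have the same local coordinate $w$. This proves the first two assertions. On $W$ the two lines are $\ker dw$ and $\ker dv$, which are different because $\Gamma'\neq0$. By symmetry it remains to show that $\partial_s\notin C^u(z)$ for $z\in A\setminus P$.

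We first bound the derivatives of $S$. From $S\circ D=\kappa(S,w)$ we get
\[
(r\,\partial_\sigma S)\circ D=\partial_s\kappa\cdot r\,\partial_\sigma S,\qquad
|\mu|\,|\partial_wS|\circ D\leq\partial_s\kappa\,|\partial_wS|+|\partial_w\kappa| .
\]
For $c>0$, the set $\{r\geq c\}$ is the positive orbit of a compact shell. The iterates of this shell converge uniformly to $A$, where $\partial_s\kappa<1$. So $r\,\partial_\sigma S$ and $\partial_wS$ are bounded on $\{r\geq c\}$. Since $r=|w|\cosh\theta$, the function $s=S(|w|\sinh\theta,w)$ of $(w,\theta)$ has bounded derivative on $\{|w|\geq c\}$.

Now let $x_j,y_j\to z$ with $y_j\in W^u_\alpha(x_j)$. Set $v=0$ on $A$. Then $v(x_j)$ and $v(y_j)$ tend to $0$, because $|v|\leq1/r$. The points $h^-(x_j)=(0,v(x_j))$ and $h^-(y_j)=(0,v(y_j))$ lie on a short $s$-segment, so $v(x_j)=v(y_j)$. Passing to a subsequence, either both points are always in $A$ or both are always in $W$.

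In the first case they lie on a local unstable manifold of $A$. The limit direction is then in the unstable plane at $z$, which does not contain $\partial_s$.

In the second case, $(0,w(x_j))$ and $(0,w(y_j))$ lie on a local unstable manifold of $L$ and converge in $\T^3$ to $h^+(z)\neq0$. So $|w(x_j)|$ is bounded away from $0$. Also $w(y_j)-w(x_j)\to0$ in $\C$, because the plane $s=0$ injects in $\T^3$. By (\ref{vw}),
\[
\Gamma(\theta(y_j))/\Gamma(\theta(x_j))=w(y_j)/w(x_j).
\]
By (\ref{hairpin}), the difference of the $\theta$-coordinates is $O(|w(y_j)-w(x_j)|)$. By the bound above, so is the difference of the $s$-coordinates. Again the limit direction is not $\partial_s$.
\end{proof}

\subsection{The product}

Let $F_0=g\times\dots\times g$ act on $X^7$, with the maximum metric. Let $G_0$ be the set of points with no coordinate in $P$ and at most one coordinate in $A\cup R$, and let $Z_0=X^7\setminus G_0$.

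\begin{prop}\label{seed}
The pair $(F_0,G_0)$ is admissible, with $n=21$ and $k=9$.
\end{prop}

\begin{proof}
Condition (\ref{room}) holds, and (A1) follows from Lemma \ref{gexp}.

The set $A\cup R$ has empty interior, so its dimension is at most $2$. Hence the compact invariant set $Z_0$ has dimension at most $n-2$. The transitive sets $A$ and $R$ share a fixed point. So any two points of $A\cup R$ are joined, within this set, by $\beta$-chains of every large length. It follows that $F_0$ is chain transitive on $(A\cup R)^7$. This set contains all limit sets of $F_0$, so $F_0$ is chain transitive on $Z_0$. By (\ref{vw}), $g$ acts properly on $W$. For any two points of $G_0$ there is a coordinate in which both lie in $W$, so $F_0$ acts properly on $G_0$. This gives (A2).

Let $y\notin R$ be asymptotic to $x$ in the future under $g$. Applying $h^+$, we see that $y$ lies on the $s$-line of $x$ if $x\notin R$, and on the $s$-line of $0$ if $x\in R$. So $y$ is a value of one of the two maps $(x,a)\mapsto x+(a,0)$ and $(x,a)\mapsto(a,0)$, which are smooth on open subsets of $X\times\R$. A point of $G_0$ has at least six coordinates outside $R$. We use these maps for six such coordinates, and a chart of $X$ for the remaining one. This requires $6+3=9$ parameters. Unstable sets are treated symmetrically, and (A3) follows.

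Each component of a vector in a stable cone of $F_0$ is zero or lies in a stable cone of $g$, and likewise for unstable cones. So Lemma \ref{gcones} gives (A4), where each plane field is the sum of six line fields and the tangent bundle of one factor.
\end{proof}

\section{Examples without regular points}\label{seclimit}

\begin{lema}\label{index}
A regular periodic point of an expansive homeomorphism is not null.
\end{lema}

\begin{proof}
Take a box centred at the point, and a large multiple $m$ of the period. Near the origin $f^m$ is a product $f_s\times f_u$. The maps $f_s$ and $f_u^{-1}$ send $B^s$ and $B^u$ into their interiors and fix only the origin, so both have index $1$. As $\mathrm{id}-f_u=-(\mathrm{id}-f_u^{-1})\circ f_u$, the index of $f_u$ is $\pm1$. So is that of $f^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo2}]
We first take $M=X^7$. Fix a complete metric on the space $\mathcal N_0$ of pairs $(F,\nu)$, where $F$ is a homeomorphism and $\nu$ is a Borel probability on $M$. Let $(V_j)$ be a basis of nonempty open sets, and let $(\varphi_j)$ be a dense sequence of continuous functions. Start with the pair $(F_0,G_0)$ of Proposition \ref{seed} and the Dirac measure $\nu_0$ at a fixed point.

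At step $j\geq1$, apply Proposition \ref{close} to $(F_{j-1},G_{j-1})$, $\nu_{j-1}$ and $V_j$. For type (a) we take $G^*=G_0$, which is possible at every step by item (3). For type (b) we take $G^*=G_{j-1}$, and we change the map only on a compact subset of $G_{j-1}$. We get an admissible pair $(F_j,G_j)$ and a measure $\nu_j$, carried by a null orbit of period $N_j>j$, with $(F_j,\nu_j)\in\interior\mathcal N_{j-1}$.

The following conditions on $(F,\nu)$ are open, and they hold at $(F_j,\nu_j)$.
\begin{enumerate}
\item[(i)] If $\dist(x,y)\geq1/j$, then $\dist(F^ix,F^iy)>\alpha$ for some $i\in\Z$.
\item[(ii)] $\nu(V_j)>0$.
\item[(iii)] For each $i\leq j$,
\[
\int\Big|\frac1{N_j}\sum_{l=0}^{N_j-1}\varphi_i\circ F^l-\int\varphi_i\,d\nu\Big|\,d\nu<\frac1j .
\]
\end{enumerate}
Choose a closed neighborhood $\mathcal N_j\subset\mathcal N_{j-1}$ of $(F_j,\nu_j)$, of diameter less than $1/j$, on which they hold. For each type we impose one more open condition, given below.

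The pairs $(F_j,\nu_j)$ converge to a pair $(f,\nu)$ which lies in every $\mathcal N_j$, and $\nu$ is $f$-invariant. By (i), $f$ is expansive. By (ii), $\nu$ has full support, so $\Omega(f)=M$. By (iii) and the ergodic theorem, $\nu$ is ergodic. Being ergodic with full support, it has no atoms.

\smallskip
\emph{Type \textup{(a)}.} Let $(K_j)$ be an increasing sequence of compact sets with union $G_0$. We require on $\mathcal N_j$ that $F$ have no point of period at most $j$ in $K_j$. This is an open condition, and it holds for $F_j$ since $N_j>j$. So all periodic points of $f$ lie in $Z_0$. They are not dense, and by Theorem \ref{teo1} no point is regular. By item (3) of Proposition \ref{close}, $f$ is a limit of homeomorphisms which form admissible pairs with $G_0$. All their orbits tend to $Z_0$ in both directions.

\smallskip
\emph{Type \textup{(b)}.} The periodic points of $F_j$ lie outside $G_j$. Each later $F_i$ agrees with $F_j$ near $M\setminus G_j$, and $f$ agrees with $F_j$ on this set. Choose an integer $m_j\geq N_j$. For each $m\leq m_j$, surround the finitely many fixed points of $F_j^m$ by disjoint closed balls $B$, such that $F_j^i(B)$ has diameter less than $\alpha$ for $0\leq i<m$. We require on $\mathcal N_j$ that the same bounds hold for $F$, that all fixed points of $F^m$ lie in the interiors of these balls, and that $F^m$ and $F_j^m$ have the same index on each ball.

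By expansivity, each ball contains at most one fixed point of $f^m$. Therefore $f^m$ and $F_j^m$ have the same fixed points, with the same indices, for $m\leq m_j$. Since $m_j\to\infty$, every orbit we created is a null periodic orbit of $f$. So null periodic points are dense. By Lemma \ref{index}, the open set of regular points is empty.

At each step we can choose between two outcomes of Proposition \ref{close}, with periods $N_j<N_j'$, and take $m_j\geq N_j'$ for both. If two sequences of choices first differ at step $j$, then the $N_j$-th iterates of their limits have different numbers of fixed points. This gives a continuum of sequences $(\#\mathrm{Fix}(f^m))$.

\smallskip
By the theorem of Oxtoby and Ulam \cite{OU}, a nonatomic probability of full support on a closed connected manifold is carried to the normalized volume by some homeomorphism. Conjugating $f$ by it proves the theorem for $n=21$.

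For $n\geq23$, take the product with a fixed hyperbolic automorphism of $\T^{n-21}$. The product is expansive and preserves volume. It is ergodic because the automorphism is mixing. For type (a) we use $Z_0\times\T^{n-21}$. For type (b) null periodic points are still dense, because the index is multiplicative, and the numbers of fixed points are multiplied by a fixed positive sequence. The absence of regular points follows as before.
\end{proof}

\section{Appendix}

If the expansivity constant is allowed to decrease, a horseshoe can take the place of the periodic orbit created by a closing slide.

\begin{proof}[Proof of Proposition \ref{entropy}]
On $W$ write $w=\exp(t\log\mu+ia)$, with $t\in\R$ and $a\in\R/2\pi\Z$. Then $g(t,a,\theta)=(t+1,a,\theta)$. By (\ref{vw}), two nearby points with the same $v$ and the same $a$ satisfy
\[
(t-t')\log\mu=\log\Gamma(\theta)-\log\Gamma(\theta').
\]
The number $(\log\Gamma)'(0)=i$ is not a real multiple of $\log\mu$. So for a small $\rho>0$ such points coincide, provided that $|\theta|,|\theta'|<2\rho$.

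On $W^3$ put $\tau=t_1$, $\xi=(t_2-t_1,t_3-t_1)$ and $\eta=(a_i,\theta_i)_{i=1}^3$. The map $F=g\times g\times g$ is $(\tau,\xi,\eta)\mapsto(\tau+1,\xi,\eta)$. Let $E$ be a diffeomorphism of $\R^2$, isotopic to the identity with compact support, which has a horseshoe $K$ of entropy as large as we wish. Take two diffeomorphisms with compact support in $\{|\tau|<2,\ |\eta|<\rho\}$, of the form
\[
\phi_1(\tau,\xi,\eta)=(\tau-\delta(\tau,\xi,\eta),\xi,\eta),\qquad \phi_2(\tau,\xi,\eta)=(\tau,E_{\tau,\eta}(\xi),\eta).
\]
Here $0\leq\delta\leq1$, with $\delta=1$ exactly on $K'=\{1\}\times K\times\{0\}$. The maps $E_{\tau,\eta}$ are obtained from the isotopy by a cutoff, with $E_{1,0}=E$. Then $F'=F\phi_1\phi_2$ is isotopic to $F$, and it acts on $K'$ as $E$ does on $K$. It remains to see that $F'$ is expansive.

Along an $F'$-orbit in $W^3$, $\eta$ is constant and $\tau$ grows by steps in $[0,1]$. If $\tau$ is bounded on a semiorbit, then $\eta=0$ and $\tau\to1$. If it is bounded on the whole orbit, the orbit lies in $K'$.

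Take two orbits which stay very close. If neither meets the supports, they coincide by Lemma \ref{gexp}. Otherwise both lie in $\{|\eta|<2\rho\}$, with $\xi$ in a fixed compact set. Suppose that $\tau\to+\infty$ on one of them. From the time at which it has $3\leq\tau\leq4$, both orbits follow $F$. Using $h^+$, we see that they then have the same coordinates $w_i$. Likewise, if $\tau\to-\infty$ in the past on one of them, then they have the same $v_i$ when it has $-4\leq\tau\leq-3$.

In particular the two orbits have the same $a_i$, whether or not $\tau$ is bounded in the future. If $\tau$ is unbounded in the past, they coincide by the first paragraph. If $\tau$ is bounded in the past only, they have the same $w_i$ and they have $\theta_i=0$, so they coincide. If $\tau$ is bounded in both directions, they lie in $K'$, where $F'$ is expansive.
\end{proof}

\begin{thebibliography}{ABP}

\bibitem[AK]{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970), 1--35.

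\bibitem[A]{A} A. Artigue, \emph{An expansive homeomorphism of a 3-manifold with a local stable set that is not locally connected}, arXiv:1801.08803.

\bibitem[ABP]{ABP} A. Artigue, J. Brum and R. Potrie, \emph{Local product structure for expansive homeomorphisms}, Topology Appl. 156 (2009), 674--685; arXiv:0805.1493.

\bibitem[FR]{FR} J. Franks and C. Robinson, \emph{A quasi-Anosov diffeomorphism that is not Anosov}, Trans. Amer. Math. Soc. 223 (1976), 267--278.

\bibitem[Fr]{Fr} D. Fried, \emph{Finitely presented dynamical systems}, Ergodic Theory Dynam. Systems 7 (1987), 489--507.

\bibitem[H]{H} K. Hiraide, \emph{Expansive homeomorphisms of compact surfaces are pseudo-Anosov}, Osaka J. Math. 27 (1990), 117--162.

\bibitem[Hi]{Hi} M. W. Hirsch, \emph{On invariant subsets of hyperbolic sets}, Essays on Topology and Related Topics, Springer, 1970, 126--135.

\bibitem[HW]{HW} W. Hurewicz and H. Wallman, \emph{Dimension Theory}, Princeton University Press, 1941.

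\bibitem[L1]{L1} J. Lewowicz, \emph{Persistence in expansive systems}, Ergodic Theory Dynam. Systems 3 (1983), 567--578.

\bibitem[L2]{L2} J. Lewowicz, \emph{Expansive homeomorphisms of surfaces}, Bol. Soc. Brasil. Mat. 20 (1989), 113--133.

\bibitem[LC]{LC} J. Lewowicz and M. Cerminara, \emph{Some open problems concerning expansive systems}, Rend. Istit. Mat. Univ. Trieste 42 (2010), 129--141.

\bibitem[NS]{NS} Z. Nitecki and M. Shub, \emph{Filtrations, decompositions, and explosions}, Amer. J. Math. 97 (1975), 1029--1047.

\bibitem[OU]{OU} J. C. Oxtoby and S. M. Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. 42 (1941), 874--920.

\bibitem[P]{P} R. Potrie, \emph{On the work of Jorge Lewowicz on expansive systems}, arXiv:1208.4394.

\bibitem[V1]{V1} J. L. Vieitez, \emph{Three dimensional expansive homeomorphisms}, Dynamical Systems (Santiago, 1990), Pitman Res. Notes Math. Ser. 285 (1993), 299--323.

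\bibitem[V2]{V2} J. L. Vieitez, \emph{Expansive homeomorphisms and hyperbolic diffeomorphisms on 3-manifolds}, Ergodic Theory Dynam. Systems 16 (1996), 591--622.

\bibitem[V3]{V3} J. L. Vieitez, \emph{Lyapunov functions and expansive diffeomorphisms on 3D-manifolds}, Ergodic Theory Dynam. Systems 22 (2002), 601--632.

\bibitem[W]{W} R. F. Williams, \emph{The ``DA'' maps of Smale and structural stability}, Global Analysis, Proc. Sympos. Pure Math. 14 (1970), 329--334.

\end{thebibliography}

\end{document}
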